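# Shintani descent and endoscopic character identities in depth zero

Claude

*Autonomous unpublished manuscript*

**0.1.** The nonabelian Fourier transform, which controls the unipotent characters of a finite reductive group [L1], is in essence the interchange of the two members of a commuting pair. Lusztig [L3] proposed that the same operation, on the centralizer of a unipotent element of the dual group, controls the unipotent characters of a $p$-adic group. A main reason for wanting such a theory is to prove that $L$-packets are stable and satisfy the endoscopic character identities, see [MW2], [ACR].

These identities are known for various classical groups [A2], [W1], for $G_2$ [T], and for regular supercuspidal packets [DR], [K], [FKS]. For general groups there are parametrizations of representations [L2], [M] and a categorical correspondence in depth zero [Z]. As far as we know, the identities have remained open in general for packets with nontrivial monodromy, where supercuspidal representations are mixed with other discrete series.

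In this paper we prove them for all depth zero discrete series of all inner forms of any unramified adjoint group, when $p$ is large. The theorem is stated in §1. The proof uses no classification.

By Shintani descent, a class function on the inner forms of a group can be read as a twisted class function over each unramified extension. In §2 we show that a function which is a character in all these readings is very rigid. In §3 we show that endoscopic transfers have this property. In §4 we show it for the characters which come from Zhu's equivalence [Z]; this step is a form of the nonabelian Fourier transform, see 4.11. The two families are compared in §5 and §6. The Appendix concerns twisted transfer factors. We do not treat small $p$ or positive depth, and we do not compare our labels with those of [L2].

*Notation.* We write $g_s,g_u$ for the semisimple and unipotent parts of $g$, and $Z(\dots)$ for a centralizer in the dual group. We identify $\bar{\mathbf Q}_l$ with $\mathbf C$. Virtual characters have complex coefficients, Jacquet modules are normalized, and traces on complexes are alternating sums.

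## 1. A theorem

**1.1.** Let $F$ be a finite extension of $\mathbf Q_p$ with residue field $\mathbf F_q$ and ramification index $e_F$. Let $F_n$ be its unramified extension of degree $n$, let $K$ be the completion of $\bigcup F_n$, and let $\sigma$ be the Frobenius automorphism.

Let $G$ be an unramified connected reductive group over $F$ with connected centre. We fix a pinning, with Borel pair $(B,T)$ and Weyl group $W$, and the Whittaker datum used in [Z]. We write $\mathbf G=G(K)$, and similarly for subgroups. Let ${}^LG=\hat G\rtimes\langle\sigma\rangle$. Semisimple elements of $\hat G$ have connected centralizers.

We assume that $p>Ce_F$, where $C$ is a large constant depending only on the root datum and the action of $\sigma$. Only finitely many root data occur below, so one $C$ serves for all of them.

The letters $P,Q$ denote standard $\sigma$-stable parabolic subgroups, with Levi subgroups $M,L$. Let $Y_M$ be the lattice of $\sigma$-fixed central cocharacters of $M$, and let $Y'_M$ consist of those with values in the derived group of $G$. We view $Y_M$ as a subgroup of $M(F)$, using a uniformizer. We also view it as a group of characters of ${}^LP$ which are trivial on $\sigma$.

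For $a\in\mathbf G\sigma^n$, $n\ge1$, let $G_a$ be the centralizer of $a$ in $\mathbf G$. If $a$ is basic (its Newton point is central), $G_a$ is the group of $F_n$-points of an inner form of $G$. If $Y_G=0$, the basic classes $c$ in $\mathbf G\sigma$ correspond to the characters of the $\sigma$-fixed part of the centre of $\hat G$. For adjoint $G$ the groups $G_c$ are all the inner forms.

**1.2.** A *parameter* is a pair $\phi=(\tau,x)\in\hat G\times\hat G\sigma$ with $x\tau x^{-1}=\tau^q$; these are the tame Langlands parameters. It is *discrete* if $x$ is semisimple and $S_\phi=Z(\tau,x)$ is finite.

A *triple* $t=(\tau,x,s)$ is a parameter with $x$ semisimple, together with a semisimple $s\in Z(\tau,x)$. We set $\theta=\tau_s$ and $e=\log\tau_u$. We choose an $\mathfrak{sl}_2$-triple $(e,h,f)$ centralized by $\theta$, $s$ and $x_0=xq^{-h/2}$.

We call $t$ *elliptic* if $z(x)=z(s)=1$ for all $z\in Y_G$ and every torus in $Z(\tau,x,s)$ is central. For elliptic $t$ we show:

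(a) *$x_0$ is bounded, $s$ has finite order prime to $p$, and $(\theta,x,s)$ determines $t$ up to conjugacy.*

(b) *If $t$ lies in ${}^LP$, then $|z(x)|>1$ for all nonzero dominant $z\in Y'_M$.*

The hyperbolic part of $x_0$ lies in a torus of $Z(\tau,x,s)$, hence is trivial. The elements of $\hat G$ which centralize $Z_{{}^LG}(s)$ and are killed by $Y_G$ form a finite group containing $s$. Its order is bounded in terms of the root datum. Now $x$ determines $h$, and $e$ lies in the unique open orbit of $Z(\theta,x,s)$ on the $q$-eigenspace of $x$ in $\operatorname{Lie}Z(\theta,s)$. This proves (a).

In (b), the highest line in the representation with highest weight $z$ is stable under $x$ and killed by $e$. So its $h$-weight is $\ge0$. If the weight is $0$, the reductive group generated by $\theta,x,s$ and $SL_2$ stabilizes the line. It then lies in a proper Levi subgroup, contradicting ellipticity.

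**1.3.** A *pair* of $G$ consists of commuting elements $c\in\mathbf G\sigma$ and $\gamma\in\mathbf G$, with $\gamma$ strongly regular. It is conjugate to some $(\beta\sigma,\gamma_0)$, where $\gamma_0\in G(F)$ has centralizer $S$ and $\beta\in S(K)$. By Kottwitz's isomorphism, a Galois-fixed $\kappa\in\hat S$ can be evaluated on $\beta$.

Let $s\in\hat G$ be semisimple and commute with some element of $\hat G\sigma$. Then $Z_{{}^LG}(s)$ is the $L$-group of an unramified endoscopic group $H=H_s$. We fix such an identification, sending $\sigma$ to a bounded element. The stable classes $\gamma_\kappa$ in $H(F)$ which match $\gamma_0$ are indexed by the Galois-fixed $\kappa\in\hat S$ conjugate to $s$.

For a stable virtual character $\Sigma$ of $H(F)$ we define a function on pairs by
$$|D_G(\gamma)|^{1/2}\operatorname{Lift}_s\Sigma(c,\gamma)=\sum_\kappa\kappa(\beta)\,\Delta(\gamma_\kappa,\gamma_0)\,|D_H(\gamma_\kappa)|^{1/2}\,\Sigma(\gamma_\kappa).\tag{a}$$
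Here $D$ is the discriminant and $\Delta$ is the Whittaker normalized transfer factor without $\Delta_{IV}$. Among its variants [KS] we take the one for which (a) is well defined and uniformizers correspond to geometric Frobenius elements. For basic $c$, (a) is the usual endoscopic transfer of $\Sigma$ to $G_c$, see [K].

**Theorem 1.4.** *Assume that $Y_G=0$. Consider the conjugacy classes of $(\phi,\rho)$ with $\phi$ discrete and $\rho\in\operatorname{Irr}S_\phi$. There is a bijection $(\phi,\rho)\mapsto\pi(\phi,\rho)$ from these to the depth zero discrete series of the groups $G_c$, $c$ basic, with the following properties. Set*
$$\Theta_{\phi,s}=\sum_\rho\epsilon_\rho\operatorname{tr}(s,\rho)\,\Theta_{\pi(\phi,\rho)}\qquad(s\in S_\phi),$$
*where $\epsilon_\rho$ is the Kottwitz sign of the group on which $\pi(\phi,\rho)$ lives.*

(a) *That group is given by the central character of $\rho$. The representation $\pi(\phi,\rho)$ is a generic representation of $G(F)$ if and only if $\rho=1$. For compatible measures, its formal degree is $\dim\rho$ times that of $\pi(\phi,1)$.*

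(b) *The restriction $\Sigma_\phi$ of $\Theta_{\phi,1}$ to $G(F)$ is stable, and $\Theta_{\phi,1}=\operatorname{Lift}_1\Sigma_\phi$. The $\Sigma_\phi$ form a basis of the stable combinations of depth zero discrete series of $G(F)$.*

(c) *Assume that $G$ is adjoint. For $s\in S_\phi$ let $\phi_s$ be $\phi$ viewed as a parameter of $H_s$. Then, at all strongly regular elements of all inner forms of $G$,*
$$\Theta_{\phi,s}=\operatorname{Lift}_s\Sigma_{\phi_s}.$$

**1.5.** The centre of $H=H_s$ need not be connected, so $\Sigma_{\phi_s}$ in (c) is defined in the usual way, by restriction. The character group of that centre is killed by $1+\sigma+\dots+\sigma^{m-1}$ for some $m$. Hence $H$ embeds in an unramified group $H'$ with the same derived group, connected centre and $Y_{H'}=0$.

We lift $\phi_s$ to a discrete parameter $\phi'$ of $H'$. This is possible because $d\mapsto\sigma(d)d^{-q}$ is surjective on the torus $\ker(\hat H'\to\hat H)$. We set $\Sigma_{\phi_s}=\Sigma_{\phi'}|_{H(F)}$. Part (c) holds for all these choices.

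## 2. A vanishing lemma

**2.1.** A pair $(c,\gamma)$ of $M$ is *elliptic* if its torus $S$ is elliptic in $M$. A *level* consists of integers $n\ge1$ and $k$, with $n$ prime to $p$. At level $(n,k)$ we use the coordinates
$$a'=\gamma^kc\in\mathbf M\sigma,\qquad a=\gamma^{-1}a'^{\,n}\in\mathbf M\sigma^n.$$
They generate the same group as $c,\gamma$.

For basic $a$, the set $\tilde M_a$ of elements of $\mathbf M\sigma$ commuting with $a$ is a twisted space for $M_a$, of the kind which occurs in base change from $F$ to $F_n$. Thus a class function on pairs gives, at each level, class functions on the spaces $\tilde M_a$. This is Shintani descent in the form used in [Ko1]. At level $(1,1)$ we have $a=c$, and characters of $\tilde M_a$ are characters of $M_c$ evaluated at $\gamma$.

**2.2.** A *system* on $G$ is a collection $\Theta=(\Theta_P)$, where $\Theta_P$ is a class function on the elliptic pairs of $M$, subject to two conditions.

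(i) Each $\Theta_P$ is a finite sum of eigenfunctions for the translations $(c,\gamma)\mapsto(cz,\gamma z')$, $z,z'\in Y_M$. The eigencharacters $\kappa(z)\chi(z')$ are its *exponents*.

(ii) For each level, each $P$ and each basic class $a\in\mathbf M\sigma^n$ there is a virtual character $\Pi_a$ of $\tilde M_a$ with the following property. If $Q\subset P$ and $(c,\gamma)$ is an elliptic pair of $L$ with coordinates $(a,a')$, then $\Theta_Q(c,\gamma)$ is the value at $a'$ of the Jacquet module $r_Q\Pi_a$. (The case $Q=P$ is included.)

A system has *depth zero* if the $\Pi_c$ at level $(1,1)$ have depth zero. It is *discrete* if, for $P\ne G$ and each exponent of $\Theta_P$, the character $\kappa|_{Y'_M}$ has finite order prime to $p$, and $|\chi(z)|<1$ for all nonzero dominant $z\in Y'_M$.

For fixed $P$, the $\Theta_Q$ with $Q\subset P$ form a system on $M$. Translations by $Y_M\times Y_M$ preserve the systems on $M$, so the eigencomponents of a system are systems. Systems can also be multiplied by characters of the Kottwitz invariants of $c$ and $\gamma$.

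**Lemma 2.3.** *A discrete system with $\Theta_G=0$ is zero.*

We first show:

(a) *Let $\Pi$ be a virtual character of $\tilde G_a$ which is zero on the elliptic elements. Assume that the restrictions of its proper Jacquet modules to elliptic elements have only exponents of modulus $<1$ on nonzero dominant elements of $Y'_M$. Then $\Pi=0$.*

Write $\Pi$ as a sum of characters induced from unramified twists of elliptic tempered characters of Levi subspaces. The latter are linearly independent on the elliptic set, see [MW3], [LH]. If $\Pi\ne0$, take a maximal Levi subspace $\tilde M$ which contributes. It is proper. On its elliptic elements, $|D|^{1/2}\Pi$ is a nonzero finite sum of eigenfunctions for $Y_M$. By Casselman's formula [LH], this function gives the Jacquet module along every parabolic subspace with Levi $\tilde M$. Two opposite ones contradict the assumption. This proves (a).

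At level $(n,k)$, replacing $a'$ by $a'z$ with $a$ fixed replaces $(c,\gamma)$ by $(cz^{1-kn},\gamma z^n)$. So (a) applies to our system, and gives:

(b) *$\Theta_P(c,\gamma)=0$ if, at some level, $a$ is basic in $G$.*

Next we show:

(c) *$\Theta_P=0$ if $P$ is maximal.*

Let $\nu:\mathbf M\rtimes\langle\sigma\rangle\to\mathbf Z$ be the valuation of the determinant on the Lie algebra of the unipotent radical of $P$, with $\nu(\sigma)=0$. Put $u=\nu(c)$ and $v=\nu(\gamma)$. Then $a$ is basic in $G$ exactly when $n(u+kv)=v$.

On one orbit of $Y'_M\times Y'_M$, view $\Theta_P$ as a function $\psi(u,v)$. It is a finite sum of exponentials in $v$, and it has a period $N$ in $u$ which is prime to $p$. Let $v>0$ and $g=\gcd(v,N)$. By (b), $\psi(u,v)=0$ as soon as $v$ has a positive divisor $d\equiv u\pmod g$ with $v/d$ prime to $p$.

Fix $u$, the residue of $v$ modulo $N$, and the exact power $p^m$ dividing $v$. We can take $d=\gcd(u,g)p^mr$, where $r\nmid pN$ is any prime factor of $v$ in a certain invertible residue class. The reciprocals of the primes in that class have infinite sum, so such an $r$ exists for a set of $v$ of density one. Thus $\psi(u,\cdot)$ vanishes on arbitrarily long runs of consecutive terms, and is zero. This proves (c).

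We conclude by induction on the rank. Let $\omega_i$ be the unit vectors on the extreme rays of the dominant chamber in $Y'_T\otimes\mathbf R$. For an exponent of $\Theta_Q$ write $|\chi|=q^{-\xi}$. Suppose that $\Theta\neq0$. Let $m>0$ be the least of the numbers $\xi(\omega_i)$, over all $Q$, all exponents and all $\omega_i\in Y_L\otimes\mathbf R$. Say it is attained at $i=j$, and let $P$ be the maximal parabolic subgroup attached to $\omega_j$.

The exponents with $\xi(\omega_j)=m$ define a nonzero system on $M$. It is discrete: the extreme rays for $M$ are spanned by the vectors $\omega_i-\langle\omega_i,\omega_j\rangle\omega_j$, $i\neq j$, and on these $\xi\ge m(1-\langle\omega_i,\omega_j\rangle)>0$. By (c) and the induction hypothesis it is zero. This contradiction proves the lemma.

**2.4.** Let $w$ be an element of the Weyl group of $M$ with $w\sigma$ elliptic. Let $S$ be $T$ with Frobenius $w\sigma$. For $\mu\in X_*(T)$ and $c=\mu\dot w\sigma$, the torus $S$ is an unramified elliptic torus of $M_c$. An element $\theta'\in\hat T$ with $w\sigma(\theta')=\theta'^{\,q}$ gives a character of $S(\mathbf F_q)$. Hence it gives a Deligne–Lusztig virtual representation $R_{w,\theta'}$ of the parahoric subgroup of $M_c$ attached to $S$.

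For a system $\Theta$ consider the function
$$(\mu,z)\mapsto\operatorname{tr}\bigl(z,\operatorname{Hom}(R_{w,\theta'},\Pi_c)\bigr),\qquad z\in Y_M.\tag{a}$$
Since $R_{w,\theta'}$ is a cuspidal function, (a) is the elliptic pairing of $\Theta_P$ with its orbital integrals. By 2.2(i), it is a linear combination of characters $\mu(s')z(x')^{-1}$. Here $s'\in\hat T^{w\sigma}$, and $x'\in\hat T\dot w\sigma$ is determined up to $\hat T$-conjugacy.

We call $(P,\theta',x',s')$ a *toral datum*. It *occurs* in $\Theta$ if the corresponding coefficient is nonzero. It is *regular* if no root of $\hat M$ is trivial on both $\theta'$ and $s'$.

Let $\mathcal E$ be the space of functions on elliptic pairs of $G$ which are invariant under $Y_G\times Y_G$ and are given, for each $c$, by a depth zero virtual character of $G_c$. It has finite dimension and carries the elliptic inner product.

## 3. Systems from endoscopy

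**3.1.** We use the following results, which rest on the fundamental lemma.

(a) Let $Y_G=0$. The space $\mathcal E$ is spanned by the functions $\operatorname{Lift}_s\Sigma$ with $H_s$ elliptic and $\Sigma$ stable, elliptic tempered and of depth zero. This combines [A1] with Waldspurger's theorem [W2] that the projector to depth zero preserves stability and commutes with transfer. The proper Jacquet modules of an elliptic tempered character have only strictly decaying exponents [He].

(b) Jacquet modules of stable virtual characters are stable [Hi].

(c) For any $s$, any stable $\Sigma$, any level and any basic $a$, the function $\operatorname{Lift}_s\Sigma$ is a virtual character of $\tilde G_a$. This is twisted spectral transfer [MW4, XI], together with the formula for transfer factors in the Appendix.

(d) In 2.4, form the sum over $(\mu,z)$ of $\mu(s')z(x')^{-1}$ times the orbital integrals of the $z$-translate of $R_{w,\theta'}$. Up to a nonzero constant, this is the lift to $M$ of the corresponding stable sum on the endoscopic group of $M$ defined by $s'$. (Compare [KV].)

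For $\theta'$ in general position, (d) is the character identity proved in [K], and the constant does not depend on $\theta'$. This implies the general case. At a given elliptic pair, the difference of the two sides is a combination of at most $|W|$ functions $\theta'\mapsto\theta'(\gamma')$, by the character formula of [DL]. If nonzero, such a combination is nonzero for a proportion at least $1/|W|$ of the $\theta'$. But the proportion of $\theta'$ not in general position is $O(1/q)$.

**Proposition 3.2.** *Let $s,\Sigma$ be as in 3.1(a). Then $\operatorname{Lift}_s\Sigma$ is the term $\Theta_G$ of a discrete system. If a toral datum $(P,\theta',x',s')$ occurs in this system, then $s'$ is conjugate to $s$. Moreover, identifying $H_s$ with $H_{s'}$, the datum $(\theta',x')$ occurs, in the sense of 2.4(a), in the Jacquet module of $\Sigma$ along the parabolic subgroup dual to $Z_{{}^LP}(s')$.*

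Set
$$\Theta_P=\sum_{s'}\operatorname{Lift}^M_{s'}(r_{s'}\Sigma).\tag{a}$$
Here $s'$ runs over the $\hat M$-classes of elements of $\hat M$ which are $\hat G$-conjugate to $s$ and commute with an element of $\hat M\sigma$. The functor $r_{s'}$ is the Jacquet functor in the statement. The sum makes sense on all pairs of $M$, by 3.1(b), and it satisfies 2.2(i).

For a torus $S\subset M$, group the terms of 1.3(a) by the $\hat M$-class of $\kappa$. The factors $\Delta$ for $G$ and $M$ agree on $S$. So Casselman's formula on $H_s$ gives
$$|D_G|^{1/2}\Theta_G(c,\gamma z)=|D_M|^{1/2}\Theta_P(c,\gamma z)$$
for every pair of $M$ and every sufficiently dominant $z\in Y_M$.

Now 3.1(c) and Casselman's formula on $\tilde G_a$ give 2.2(ii) for $P=G$. The same argument, applied to each term of (a), gives it for all $P$. The system is discrete by 3.1(a) and the bound on the order of $s$ in 1.2.

By Fourier inversion in $\beta$, lifts to $M$ from nonconjugate $s'$ are orthogonal, and each lift multiplies the elliptic pairing by a nonzero constant. So the remaining assertions follow from (a) and 3.1(d).

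## 4. Systems from the dual group

**4.1.** Let $I$ be the standard Iwahori subgroup of $\mathbf G$. A superscript $+$ denotes a pro-unipotent radical. Let $\mathcal H_G$ be the monoidal category of tamely monodromic complexes on $I^+\backslash\mathbf G/I^+$. We also consider such complexes on $\mathbf G\sigma^n$. Let $\Delta_{w,\theta'}$ be the standard object on the cell $w$ with generalized monodromy $\theta'$, taken without the perverse shift. It is invertible between the corresponding blocks. We write all functors with compact supports.

We use the following theorems of Zhu [Z]. Statement (b) is the monodromic form of Bezrukavnikov's equivalence [AB], [B]; see also [DT], [YZ].

(a) Let $\operatorname{Ch}(\mathcal K)$ be the average of $\mathcal K$ under conjugation, with stalk $R\Gamma_c(\mathbf G/I^+,\mathcal K(g^{-1}ag))$ at $a$. Then $\operatorname{Ch}$ identifies the categorical trace of $\sigma^n$ on $\mathcal H_G$ with the category of tame sheaves on $\mathbf G\sigma^n/\mathbf G$. This category is glued from the categories of depth zero representations of the groups $G_a$. The basic classes are closed. The gluing functors preserve compact objects, and a compact object is supported on finitely many classes.

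(b) There is a monoidal equivalence, compatible with Frobenius, between $\mathcal H_G$ and ind-coherent sheaves on $\hat B/\hat B\times_{\hat G/\hat G}\hat B/\hat B$, completed along the elements whose semisimple part has finite order prime to $p$. It takes Gaitsgory's central functor to the central functor $E\mapsto E\otimes\mathcal O$. It takes the Wakimoto filtration to the filtration by line bundles on the diagonal. It takes the standard object of a finite simple reflection to a shifted line bundle on the corresponding component.

(c) For $n=1$, (a) and (b) induce an equivalence $\mathbb L$ with ind-coherent sheaves on the stack $\mathcal L$ of parameters. It takes the depth zero part of the Gelfand–Graev representation to $\mathcal O_{\mathcal L}$.

**4.2.** We need the sheaf version of Bernstein's embedding of Hecke algebras. Let $N,\bar N$ be the unipotent radicals of $P$ and its opposite. Let $M^-$ be the monoid of $m\in\mathbf M$ with $m^{-1}(I\cap\mathbf N)m\subset I$ and $m(I\cap\bar{\mathbf N})m^{-1}\subset I$.

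For $\mathcal K\in\mathcal H_M$ supported on $M^-$, let $\iota_P(\mathcal K)$ be the direct image of $1\boxtimes\mathcal K\boxtimes1$ under
$$(I\cap\bar{\mathbf N})\times M^-\times(I\cap\mathbf N)\to\mathbf G.$$
By the Iwahori factorization, a convolution of any number of copies of this space has the same form, with $M^-$ replaced by the convolution of copies of $M^-$. So $\iota_P$ is monoidal.

A strictly antidominant $z\in Y_M$ is central in $\mathcal H_M$, and $\iota_P(z)$ is invertible. Since $\mathcal H_M$ is obtained from its part on $M^-$ by inverting $z$, we get a monoidal functor $\iota_P:\mathcal H_M\to\mathcal H_G$. We twist its Frobenius structure by the square root of the modulus character, as for normalized induction.

These functors are transitive in $P$, and $\iota_B$ gives the Wakimoto sheaves up to shift. (Their values on standard objects appear in [RS].) Let $I'$ be another Iwahori subgroup with $I'\cap\mathbf M=I\cap\mathbf M$, lying far away in the chamber of $P$. The same factorization shows that the functor defined by $I'$ is conjugate to $\iota_P$, by the invertible kernel on $I'^+I^+$.

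**4.3.** Until the end of §4 we fix an elliptic triple $t=(\tau,x,s)$. Let $\mathcal S$ be the Slodowy slice at $e$ in $\operatorname{Lie}Z(\theta)$. Let $X$ be the variety of $(v,\hat B')$, where $\hat B'$ is a Borel subgroup containing $\theta$ and $v\in\mathcal S\cap\operatorname{Lie}\hat B'$. It is a smooth variety, projective over $\mathcal S$.

An element $y=x^ns^j$ acts on $X$ by conjugation, followed by multiplication of $v$ by $q^{-n}$. If $n\ne0$, then $y$ has no eigenvalue $1$ on $\mathcal S-e$, since $x_0$ and $s$ are bounded.

By 4.2, 4.1(b) and pullback along $v\mapsto\theta\exp v$, the category $\mathcal H_M$ acts by kernels on the complexes on $X$ supported over nilpotent $v$. An object $\mathcal K$ on $\mathbf M\sigma^n$, combined with $y$, gives an endofunctor $\mathcal Ky$. Let $\operatorname{Tr}(\mathcal Ky)$ be the cohomology of the restriction of its kernel to the diagonal. For $n\geq1$ this restriction is supported over $e$, so $\operatorname{Tr}(\mathcal Ky)$ has finite dimension for standard $\mathcal K$.

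The functor $\mathcal K\mapsto\operatorname{Tr}(\mathcal Ky)$ is a twisted trace, so it factors through $\operatorname{Ch}$. For basic $a\in\mathbf M\sigma^n$ we get a complex $V^P_{a,y}$ of depth zero representations of $M_a$ such that
$$R\operatorname{Hom}(\operatorname{Ch}(\mathcal K),V^P_{a,y})=\operatorname{Tr}(\mathcal Ky)^*\tag{a}$$
whenever $\operatorname{Ch}(\mathcal K)$ is supported on the class of $a$. It has finite length, because every irreducible representation of a finite reductive group occurs in a Deligne–Lusztig character [DL].

Suppose that $a'\in\mathbf M\sigma^{n'}$ commutes with $a$, and let $y'=x^{n'}s^{j'}$. Then $(a',y')$ acts on $V^P_{a,y}$ by transport of structure. The element $(a,y)$ acts trivially, since an automorphism acts trivially on its own trace.

For $P=G$ and $y=x$, base change identifies $\operatorname{Tr}(\mathcal Kx)$ with the fibre of $\mathbb L\operatorname{Ch}(\mathcal K)$ at $(\tau,x)$. For discrete parameters, representations are already obtained from these fibres in [Z].

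**4.4.** We show:

(a) *Let $Q\subset P$. Let $a,a'$ be as in 4.3, lying in $\mathbf L\rtimes\langle\sigma\rangle$ and normalizing a parahoric subgroup $\mathcal P_L$ of $\mathbf L$. Assume that $a$ is basic in $M$. Then the $\mathcal P_L^+$-invariants of $V^Q_{a,y}$ and of $r_QV^P_{a,y}$ are isomorphic, compatibly with $(a',y')$.*

Choose a point of the building in the facet of $\mathcal P_L$, whose image in the reduced building of $L$ is fixed by $a,a'$. Move it to a distant general position along $Y_L\otimes\mathbf R$. Its parahoric subgroup $\mathcal P\subset\mathbf M$ is normalized by $a$ and has the same reductive quotient as $\mathcal P_L$.

By 4.2, we may compute the functor $\mathcal H_L\to\mathcal H_M$ with an Iwahori subgroup contained in $\mathcal P$. On objects supported on $\mathcal P_La$ it is then the obvious identification with objects on $\mathcal Pa$. So the $\mathcal P_L^+$-invariants of $V^Q_{a,y}$ are the $\mathcal P^+$-invariants of $V^P_{a,y}$.

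It is enough to treat strictly antidominant $a'$. Its action is induced by $a'$ and the Radon kernel between $\mathcal P$ and $a'\mathcal Pa'^{-1}$. For $\mathcal K$ on $\mathcal Pa$, the stalk of $\operatorname{Ch}(\mathcal K)$ is a direct sum over the fixed points of $a$ on $\mathbf M/\mathcal P$. An entry of the induced map is a local term for a correspondence covering the Frobenius map $a$ of this base. Such a correspondence contracts near each fixed fibre. Hence the entry may be computed after restricting the kernel to the two fibres concerned ([V, 2.1.3], [GV]).

So the entry is zero unless the two points are in the relative position of the kernel. In that position it is the identification of the fibres. Thus $a'^{-1}$ acts on the $\mathcal P^+$-invariants by its normalized Hecke operator, and this operator is invertible. Jacquet's lemma now gives (a).

**4.5.** Let $l:\mathbf G\rtimes\langle\sigma\rangle\to\mathbf Z/2$ be the pairing of the Kottwitz invariant with the sum of the positive roots. The object $\iota_B(\mu)$ is a Wakimoto sheaf with a shift of parity $l(\mu)$. To remove the resulting signs, we shift $V^P_{a,y}$ by $l(a)$ and multiply the action of $(a',y')$ by $(-1)^{l(a')(1+l(a))}$. We make the same change in $\mathbb L$.

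The assertions in 4.3 and 4.4 are unaffected. Traces are multiplied by $(-1)^{l(a)+l(a')+l(a)l(a')}$, which has the same value at all levels. We show:

(a) *The eigencharacters of $Y_M$ on the cohomology of $V^P_{a,y}$ have the form $z\mapsto z(gyg^{-1})^{-1}$, where $g\in\hat G$ conjugates $\tau$ and $y$ into ${}^LP$.*

It is enough to consider 4.3(a) with $\mathcal K=\Delta_{w,\theta'}$ and $z$ antidominant. The element $z$ acts through the obvious commutation of $\iota_P(z)$ with $\iota_P(\mathcal K)$. This commutation is multiplicative in $\mathcal K$, so to identify it we may assume that $w\in M^-$.

Let $E$ be the irreducible representation with extremal weight $z$. Up to shift, $\iota_P(z)$ is the bottom step of the Wakimoto filtration of the central sheaf of $E$. The two agree on the cell of $z$, where the family defining the nearby cycles is smooth. Hence the central structure restricts to the obvious commutation, up to the sign $(-1)^{l(z)l(w)}$ in the commutativity constraint.

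On the dual side the central structure is the tautological one of $E\otimes\mathcal O$. The object $\iota_P(z)$ is a shifted line subbundle coming from $\hat G/\hat P$, and the kernel of $\iota_P(\mathcal K)$ lies over the diagonal of $\hat G/\hat P$. So, near each point of the support of the trace, the eigenvalue of $z$ is given by the action of $y$ on that line. The remaining sign is the one we have just removed. This proves (a).

The orientation conventions in (a) are the same for all groups. We fix them so that tori give class field theory as in 1.3. That $\hat P$ then appears, rather than its opposite, can be read off from $PGL_2$: for regular unipotent $\tau$, the complex $V^G_{\sigma,x}$ is generic and has one-dimensional Iwahori invariants, so it is a twist of the Steinberg representation.

**Proposition 4.6.** *At level $(n,k)$ put $y'=s^kx$ and $y=s^{-1}y'^{\,n}$. For an elliptic pair $(c,\gamma)$ of $M$, let $\Theta^{n,k}_P(c,\gamma)$ be the value of the character of $V^P_{a,y}$ at $(a',y')$. Then $\Theta_P^{n,k}$ is independent of $(n,k)$. These functions form a system $\Theta_t$ of depth zero, with $\Theta_{t,G}\in\mathcal E$.*

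The proof is given in 4.7–4.9.

**4.7.** We first prove independence of $n$. The formula of [SS] for characters at elliptic elements holds for twisted spaces, with the same proof. It expresses $\Theta_P^{n,k}(c,\gamma)$ as a signed sum of the traces of $(a',y')$ on $\mathcal P^+$-invariants. The sum is over the finitely many parahoric subgroups $\mathcal P\subset\mathbf M$ normalized by $c$ and $\gamma$. Neither this set nor the signs depend on the level.

Fix $\mathcal P$, which we may take to be standard, and put $\mathsf L=\mathcal P/\mathcal P^+$. The element $a'$ acts on $\mathsf L$ as a Frobenius map; let $\Gamma$ be its fixed group. For $g\in\Gamma\gamma$ let $f_n(g)$ be the trace of $(a',y')$ on the $\mathcal P^+$-invariants of $V^P_{g^{-1}a'^n,y}$. We must show that $f_n$ is independent of $n$.

Let $\Psi$ be a standard object on $\mathsf La'$ which gives a Deligne–Lusztig character $R$ of $\Gamma$. Let $\mathcal F$ be a conjugation-equivariant constructible complex on $\mathsf L\gamma^{-1}$, with a Weil structure for $a'$ and trace function $\chi_{\mathcal F}$. Then $\Phi=\mathcal F*\Psi^n$ is an object on $\mathsf La$ which commutes with $\Psi$. So $\Psi$ acts on the average of $\Phi$ under $\mathsf L$-conjugation. Let $b_n(g)$ be the trace of $\Psi^{-1}$ on the stalk of this average at $g^{-1}a'^{\,n}$.

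By Lang's theorem, the groupoid of commuting elements of $\mathsf La\times\mathsf La'$ modulo $\mathsf L$ is $\Gamma\gamma$ modulo $\Gamma$. Hence 4.3(a) gives, up to the constant sign in 4.5,
$$\operatorname{tr}(\Psi^{-1},\operatorname{Tr}(\Phi y))=|\Gamma|^{-1}\sum_{g\in\Gamma\gamma}f_n(g)b_n(g).\tag{a}$$
In 4.8 we show:

(b) $b_n(g)=(\chi_{\mathcal F}*R)(g^{-1})$;

(c) *the left side of (a) is independent of $n$.*

The functions $\chi_{\mathcal F}$ span the class functions on $\Gamma\gamma^{-1}$, and every irreducible character of $\Gamma$ occurs in some $R$. So the functions in (b) span the class functions on $\Gamma\gamma$. Thus (a), (b), (c) show that $f_n$ is independent of $n$.

**4.8.** We prove 4.7(b). Averaging commutes with convolution by $\mathcal F$. By Grothendieck's trace formula, it is therefore enough to show that the trace of $\Psi^{-1}$ on the stalk of the average of $\Psi^n$ at $va'^{\,n}$, $v\in\Gamma$, is $R(v)$.

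This stalk is an isotypic part, for a finite torus, of the cohomology of a variety of sequences $(x_i)_{i\in\mathbf Z}$ in the basic affine space of $\mathsf L$. Consecutive terms are in the relative position given by $\Psi$, and $x_{i+n}=va'^{\,n}x_i$. The operator is pullback by $\varrho:(x_i)\mapsto(a'x_{i-1})$, and $\varrho^n=v^{-1}$.

Since $p\nmid n$, we can write $v^{-1}=v_0u^n$, with $v_0$ semisimple, $u$ unipotent and both powers of $v$. Let $\zeta$ be an element of the finite torus, with norm $N\zeta$. Then $\varrho u^{-1}\zeta$ has order prime to $p$. Its fixed points are determined by $x_0$. They form the fixed locus of $(v_0,N\zeta)$ on the Deligne–Lusztig variety for the Frobenius map $a'u^{-1}$. By [DL, 3.2], after averaging over $\zeta$, our trace is the value at $v_0u$ of the Deligne–Lusztig character for $a'u^{-1}$.

As $p$ is good, $u$ lies in the connected centralizer of $v$. So Lang's theorem allows us to replace $a'u^{-1}$ by $a'$. As Green functions are rational, we may replace $u$ by $u^n$. This gives the trace of pullback by $v^{-1}$, which is $R(v)$.

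We prove 4.7(c). We write $\Phi,\Psi,\mathcal F$ for the functors $\Phi y,\Psi y',\mathcal Fs^{-1}$, restricted to the block on which $\Psi$ is invertible. Let $\mathcal O_e$ be the pullback to $X$ of the Koszul complex of the point $e\in\mathcal S$. The functors $\Phi\otimes\mathcal O_e$ and $\Psi\otimes\mathcal O_e$ have coherent kernels with proper support. So they define commuting endofunctors of the derived category of a smooth compactification of $X$.

Lefschetz reciprocity [P], [BN] applies to two commuting endofunctors of a smooth proper category. It says that the trace of the adjoint of the second on $\operatorname{Tr}$ of the first equals the trace of the first on $\operatorname{Tr}$ of the second. Using the Koszul filtration on both sides, we get
$$d(y)\,d(y')\operatorname{tr}(\Psi^{-1},\operatorname{Tr}\Phi)=d(y)\operatorname{tr}(\Phi\otimes\mathcal O_e,\operatorname{Tr}\Psi).$$
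Here $d(y),d(y')$ are the alternating traces on the Koszul generators, and they are nonzero by 4.3. Now $\Psi$ acts trivially on $\operatorname{Tr}\Psi$, so on the right we may replace $\Phi$ by $\mathcal F$. Since $y'$ does not depend on $n$, this proves 4.7(c).

**4.9.** Fix $k$. At level $(n,k)$ the action of $z\in Y_M$ on $V^P_{a,y}$ corresponds to the translation $(a',\gamma)\mapsto(a'z,\gamma z^n)$. By 4.5(a), its eigenvalues lie in a finite set independent of $a$. Taking $n=1,2$, we obtain 2.2(i).

The moduli of these eigenvalues are $q^{-n\xi(z)}$, with $\xi$ in a finite set independent of $n$. Since $n$ is unbounded, every exponent of $\Theta_P^{n,k}$ has modulus $1$ in the variable $a'$. Hence the part of $V^P_{a,y}$ with given $\xi$ accounts exactly for the exponents of modulus $q^{-\xi}$ in $\gamma$. So independence of $n$ holds for each $\xi$ separately.

The $n$-th power of $(a',y')$ acts as $(\gamma,s)$, and $\gamma$ is compact modulo $Y_M$. So on the $\xi$-part all eigenvalues of $(a',y')$ have modulus $q^{-\xi(\nu_\gamma)}$, where $\nu_\gamma$ is the Newton point of $\gamma$. Taking complex conjugates, we find:

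(a) *The character of $V^P_{a,y}$ at $(a',y')^{-1}$ is also independent of $n$.*

Apply (a) to the triple $(\tau,x,s^{-1})$ and the pair $(c,\gamma^{-1})$, with $k=0$ and $n=1,2$. It says that $(c,x)^{-1}$ has the same character on $V^P_{\gamma c,sx}$ and on $V^P_{\gamma c^2,sx^2}$. On the first complex this element acts as $(\gamma^2c,s^2x)$, and on the second as $(\gamma c,sx)$. Therefore $\Theta_P^{1,2}=\Theta_P^{2,1}$. Replacing $(c,x)$ by $(\gamma^jc,s^jx)$, we get independence of $k$.

Now 2.2(ii) follows from 4.4(a) and the formula of [SS]. Invariance under $Y_G\times Y_G$ follows from 4.5(a). Proposition 4.6 is proved.

**Proposition 4.10.** (a) *If a regular toral datum $(P,\theta',x',s')$ occurs in $\Theta_t$, then $t$ can be conjugated so that $(\theta,x,s)=(\theta',x',s')$ and $\tau\in\hat P$.*

(b) *Some regular toral datum occurs in $\Theta_t$.*

The number 2.4(a) is the trace of $(z,s)$ on $\operatorname{Tr}(\mathcal Kx)^*$ for a standard object $\mathcal K$. After conjugation we may assume that $\mathcal K$ is a product of standard objects and their inverses which lifts $\mu w$.

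Its kernel is supported on pairs of points of $X$ with the same $v$ and the same parabolic subgroup of type $\hat P$. Over regular semisimple $v$, the standard object of a simple reflection agrees with its inverse up to an even shift. So there the kernel is a shifted line bundle on the graph of $w$. Its class is the one for $\mu=0$ multiplied by the line bundle of $\mu$, with the sign removed in 4.5.

We split the trace according to the eigenvalue of $z$, as in 4.5, and apply the localization theorem for $s$. The group $Z(\theta,s)$ has full rank, so the general $v\in\mathcal S^s$ is regular semisimple. Hence $X\to\mathcal S$ is étale at the generic points of $X^s$, and the factors from the normal bundles cancel. The variety $X^s\times_{\mathcal S^s}X^s$ has the same dimension as $X^s$, so only cycles of top dimension contribute.

Thus the coefficient of $(P,\theta',x',s')$ is, up to a nonzero factor, an intersection number in $X^s\times X^s$ of the graph of $x$ with the closure of the graph of $w$. It is taken over the points where $(\theta,s)$ has image $(\theta',s')$ in the torus quotient of $\hat B'$, and where the eigencharacter in 4.5 is $z(x')^{-1}$.

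Assume that the datum is regular. Then, in the Levi quotient of type $\hat M$, the connected centralizer of $(\theta,s)$ is a torus. So there is a unique Borel subgroup containing $\theta,s$ in position $w$ with $\hat B'$, and the closure above is the graph of an isomorphism. The intersection is the fixed locus of the automorphism $w^{-1}x$, a power of which lies in a torus acting on $X^s$. The intersection number is therefore the Euler characteristic of that locus.

The locus consists of the $\hat B'$ which contain $\tau$ and for which $(\hat B',\theta,x,s)$ is conjugate to $(\hat B,\theta',x',s')$. This proves (a).

For (b), choose an $x$-stable Borel pair of $Z(\theta,s)^0$ for which $h$ is dominant. We may call its torus $\hat T$. Let $\hat M$ be the centralizer of $(\hat T^x)^0$. Let $\hat P$ be an $x$-stable parabolic subgroup with Levi $\hat M$ for which $h$ is dominant. After conjugation, $(P,\theta,x,s)$ is a regular toral datum.

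Without the condition $\tau\in\hat B'$, the locus above is one projective orbit of $Z(\theta,x,s)$. That condition holds on the whole orbit, because the $q$-eigenspace of $x$ lies in the nilradical of $\operatorname{Lie}\hat P$. So the Euler characteristic is positive. This proves (b).

**4.11.** Assume that $G$ is split, $\tau$ is unipotent, $x_0=\bar x\sigma$ and $\bar x^n=1$. At level $(n,0)$ we have $y=s^{-1}q^{nh/2}\sigma^n$. So 4.6 says that Shintani descent from $F_n$ to $F$ takes the twisted character attached to the commuting pair $(s^{-1},\bar x)$ to the character attached to $(\bar x,s)$. This is the interchange mentioned in 0.1.

## 5. A basis

**5.1.** We show:

(a) *$\dim\mathcal E$ is at most the number of conjugacy classes of elliptic triples.*

Let $\lambda$ be a point of the coarse space of $\mathcal L$ on which $Y_G$ is trivial, and let $\mathcal L_\lambda$ be its fibre. Let $\mathcal G$ be a coherent sheaf on $\mathcal L_\lambda$. The $!$-restriction of $\mathbb L^{-1}\mathcal G$ to a basic class is compact and admissible, hence of finite length. Summing its elliptic characters over the $Y_G$-translates of $c$, we get $\operatorname{ch}\mathcal G\in\mathcal E$. This does not change when $\mathcal G$ is tensored with $z\in Y_G$.

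Let $\mathcal E_\lambda$ be the span of these elements. By Schur's lemma, $\mathcal E$ is the orthogonal sum of the $\mathcal E_\lambda$, so almost all of them are zero.

Filter $\mathcal E_\lambda$ by the closure order on the class of $\tau$. The part of $\mathcal L_\lambda$ with given $\tau$ is a finite disjoint union of stacks $\mathcal U/Z$. Here $Z=Z(\tau,x)$ with $x$ semisimple, and $\mathcal U$ is the unipotent variety of $Z$. So the graded pieces of $\mathcal E_\lambda$ are quotients of the complexified Grothendieck groups $K^Z(\mathcal U)$.

Let $\mu$ be a nontrivial cocharacter of $Z$ with values in the derived group of $\hat G$. Let $J\subset Z(\tau)$ be the product of the attracting subgroup of $\mu$ and the unipotent radical of $Z(\tau)$. Put $J_0=J\cap Z$. We show:

(b) *The image of $K^{J_0}(\mathcal U\cap J_0)\to K^Z(\mathcal U)$ maps to zero in the graded piece.*

Let $U$ be the unipotent radical of $J$. Let $A\subset Jx$ consist of the elements whose semisimple part is conjugate to $x$ modulo $U$. Then $A/J=(\mathcal U\cap J_0)/J_0$. Every equivariant class on $A$ comes from $A/U$, so it can be carried to $\mu(r)A$ for $r\in\mathbf C^*$.

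Push this family forward to the stratum of $\tau$ in $\mathcal L$, and extend it coherently to the closure of its support. The member at $r$ lies over a point $\lambda_r$ which is not constant in $r$. Its image under $\operatorname{ch}$ is a regular function of $r$, and is zero for almost all $r$. Hence it is zero at $r=1$. This proves (b).

Let $s\in Z$ be semisimple, and assume that $Z_Z(s)$ contains a noncentral torus. Take $\mu$ general in a maximal torus of $Z_Z(s)$, with values in the derived group of $\hat G$. We show:

(c) *The map in (b) is surjective after localization at $s$.*

We may divide $Z$ by its unipotent radical, so that $\mathcal U$ has finitely many orbits. Let $v\in\mathcal U$, and let $s'$ be a conjugate of $s$ commuting with $v$. Consider the fibre over $v$ of $Z\times^{J_0}(\mathcal U\cap J_0)$; it is projective. It is enough to find a $Z_Z(v)$-equivariant class on this fibre whose Lefschetz number at $s'$ is nonzero.

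The fibre has an $s'$-fixed point, since $J_0$ contains $s$ and a Borel subgroup of $Z_Z(s)^0$. Take an orbit of least dimension containing a fixed point, and extend $\sum(-1)^i\Omega^i$ to its closure. The Lefschetz number of this class is the Euler characteristic of the fixed locus. That locus is a nonempty union of projective homogeneous spaces, so the number is positive. This proves (c).

Thus the contribution of $(\tau,x)$ is a quotient of a module over the representation ring of $Z$, supported at those $s$ for which $(\tau,x,s)$ is elliptic. If such an $s$ exists, then $x_0$ is bounded, so $Z$ is reductive. Moreover $Z^0$ is a torus, since a semisimple automorphism of a nontrivial semisimple group fixes a nontrivial torus. So $\mathcal U$ is a point. Modulo the relations $z=1$ for $z\in Y_G$, the local ring at $s$ of the representation ring is $\mathbf C$. This proves (a).

**Proposition 5.2.** (a) *The systems $\Theta_t$ are discrete.*

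(b) *The functions $\Theta_{t,G}$, for $t$ elliptic up to conjugacy, form a basis of $\mathcal E$.*

(c) *A depth zero system in which no regular toral datum occurs is zero.*

We argue by induction on the semisimple rank. Proper Levi subgroups have connected centre, so (c) holds for them.

Take an exponent of $\Theta_{t,P}$, $P\neq G$. The corresponding system on $M$ is nonzero, so a regular datum occurs in it. By 4.10(a), the exponent is $z(s)z'(x)^{-1}$ for some conjugate of $t$ lying in ${}^LP$. Now (a) follows from 1.2(a),(b).

By 4.10 and 1.2(a) we have:

(d) *For each elliptic $t$ there is a regular datum which occurs in $\Theta_t$ and in no $\Theta_{t'}$ with $t'$ not conjugate to $t$.*

So the systems $\Theta_t$ are linearly independent. By (a) and 2.3, so are the functions $\Theta_{t,G}$. Together with 5.1(a), this proves (b).

Let $\Theta$ be as in (c). By induction, $\Theta_P=0$ for $P\ne G$. After taking an eigencomponent and twisting as in 2.2, we may assume that $\Theta_G\in\mathcal E$. By (a), (b) and 2.3, $\Theta$ is a linear combination of the $\Theta_t$. By (d) it is zero.

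## 6. Proof of the theorem

**6.1.** In this section $Y_G=0$. Let $s,\Sigma$ be as in 3.1(a). By 3.2, 5.2 and 2.3, the whole system of $\operatorname{Lift}_s\Sigma$ is a linear combination of the $\Theta_{t'}$. By 2.3(a), the same relation holds between the virtual characters of each $G_c$. By 3.2 and 5.2(d), only triples $t'$ whose third component is conjugate to $s$ occur.

These lifts span $\mathcal E$, and the $\Theta_{t}$ are linearly independent. Hence:

(a) *For fixed $s$, the lifts from $H_s$ in 3.1(a) span the same space as the $\Theta_t$ with $t=(\tau,x,s)$.*

A triple $(\phi,1)$ is elliptic exactly when $\phi$ is discrete. So (a) gives 1.4(b), once we know that $\Theta_{(\phi,s)}$ has the form stated in 1.4.

**6.2.** Let $\phi=(\tau,x)$ be discrete, lying over $\lambda$. The elliptic triples over $\lambda$ are the $(\phi,s)$ with $s\in S_\phi$. By 4.4(a), 4.5(a), 1.2(b) and Casselman's criterion, all constituents of $V^G_{c,x}$ are square integrable. So the set $\Pi$ of discrete series lying over $\lambda$ is an orthonormal basis of $\mathcal E_\lambda$, and $|\Pi|=|\operatorname{Irr}S_\phi|$.

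The point $\phi$ is open in $\mathcal L$. For $\mathcal G$ coherent on $\mathcal L_\lambda$, let $r(\mathcal G)\in R(S_\phi)$ be the dual of its fibre at $\phi$. Every element of the representation ring $R(S_\phi)$ arises from a virtual $\mathcal G$. For a representation $\pi$ of a basic $G_c$, the value of $r(\mathbb L\pi)$ at $s$ is the elliptic pairing of $\Theta_{(\phi,s)}$ with $\pi$, by 4.3(a) and [SS].

If $c$ is not basic, $G_c$ has noncompact centre. Then a representation of finite length is the cone of an endomorphism of a finitely generated one. So it contributes zero to $r$ and to Euler characteristics of $\operatorname{Ext}$. Thus $r(\mathcal G)$ can be computed from either the $*$- or the $!$-restrictions to the basic classes.

It follows that $r:\mathbf Z\Pi\to R(S_\phi)$ is surjective, hence bijective. Transport the inner product of $\mathbf Z\Pi$ to $R(S_\phi)$. Then
$$\sum_i(-1)^i\dim\operatorname{Ext}^i(\mathcal G,\mathcal G')=(r(\mathcal G),r(\mathcal G')).$$

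By Luna's slice theorem, a representation of $Z(\theta,x)$ defines a vector bundle on the formal neighbourhood of $\mathcal L_\lambda$. Tensoring with it is adjoint to tensoring with its dual. The restriction map $R(Z(\theta,x))\to R(S_\phi)$ is surjective, because $Z(\theta,x)/S_\phi$ is open in a vector space. Therefore
$$(\xi,\xi')=|S_\phi|^{-1}\sum_sm(s)\xi(s)\overline{\xi'(s)}$$
for some $m\in R(S_\phi)$ with positive values.

By 4.1(c), the depth zero Gelfand–Graev representation is projective with endomorphism ring $\mathcal O(\mathcal L)$. So there is exactly one generic irreducible $\pi_0$ over $\lambda$. The fibre of $\mathcal O_{\mathcal L}$ is trivial, so $\pi_0$ has coefficient $1$ in every $\Theta_{(\phi,s)}$. Thus $\pi_0\in\Pi$ and $r(\pi_0)=1$.

Hence the numbers $m(s)$ have average $1$. Their product is a positive rational integer. By the inequality of arithmetic and geometric means, $m=1$.

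So $r$ takes $\Pi$ to the irreducible characters, up to signs. We define $\pi(\phi,\rho)\in\Pi$ by $r(\pi(\phi,\rho))=\pm\rho$. Then
$$\Theta_{(\phi,s)}=\sum_\rho\pm\operatorname{tr}(s,\rho)\,\Theta_{\pi(\phi,\rho)}.\tag{a}$$

**6.3.** Let $\delta=\sum\epsilon(G_c)d(\pi)\Theta_\pi\in\mathcal E$. The sum is over all depth zero discrete series, $d(\pi)$ is the formal degree, and $\epsilon$ is the Kottwitz sign.

On test functions $(f_c)$, the distribution $\sum_c\epsilon(G_c)f_c(1)$ depends only on the sum over $c$ of the stable orbital integrals [Ko2]. This sum vanishes for pseudo-coefficients of a lift with $s\neq1$. By the Plancherel formula, $\delta$ is therefore orthogonal to all such lifts. By 6.1(a), it is a linear combination of the $\Theta_{(\phi,1)}$ with $\phi$ discrete.

It follows that every depth zero discrete series is some $\pi(\phi,\rho)$. Comparing coefficients with 6.2(a), we see that the sign there is $\epsilon_\rho$, and that $d(\pi(\phi,\rho))=\dim\rho\cdot d(\pi(\phi,1))$.

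Let $s$ be central and $\sigma$-fixed. Multiply $\Theta_{(\phi,1)}$ on each $G_c$ by the value of $s$ on $c$. The result lies in $\mathcal E_\lambda$, is a lift for $s$, and contains $\pi_0$ with coefficient $1$. So it equals $\Theta_{(\phi,s)}$. Hence $c$ is given by the central character of $\rho$. This completes the proof of 1.4(a),(b).

**6.4.** Let $G$ be adjoint, let $t=(\phi,s)$, and let $\Sigma=\Sigma_{\phi_s}$ be as in 1.5. By 6.1, $\operatorname{Lift}_s\Sigma$ is a linear combination of the $\Theta_{t'}$.

Suppose that $t'$ occurs, and take a regular datum $(P,\theta',x',s')$ for $t'$ as in 5.2(d). By 3.2 we may assume that $s'=s$, and then $(\theta',x')$ occurs in a Jacquet module of $\Sigma$. Inducing a Deligne–Lusztig character from $H$ to $H'$ gives the sum of those attached to the extensions of $\theta'$. So some lift of $(\theta',x',1)$ to ${}^LH'$ occurs in the system $\Theta_{(\phi',1)}=\operatorname{Lift}_1\Sigma_{\phi'}$.

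This lift is a regular datum for $H'$. By 4.10(a) for $H'$, the pair $(\theta',x')$ is $\hat H$-conjugate to $(\theta,x)$. By 1.2(a), $t'$ is conjugate to $t$. Thus $\operatorname{Lift}_s\Sigma$ is a multiple of $\Theta_t$.

To find the multiple, for a virtual character $\Theta$ of $G(F)$ put
$$\omega(\Theta)=|W^\sigma|^{-1}\lim|D(\gamma)|^{1/2}\Theta(\gamma),$$
where $\gamma\to1$ along a regular ray in $T(F)$. By [MW1], $\omega(\Theta)$ is the average of the Whittaker multiplicities of $\Theta$ over the Whittaker data. An adjoint group has only one datum, so $\omega(\Theta_t)=1$. A stable character has the same multiplicity for all data, so $\omega(\Sigma)=\omega(\Sigma_{\phi'})=1$.

As $\hat G$ is simply connected, the class of $s$ corresponds to a $\sigma$-fixed point of the fundamental alcove. So this class meets $\hat T^\sigma$ in a single $W^\sigma$-orbit, and $T$ is also a minimal Levi subgroup of $H$. Hence, for $\gamma_0\in T(F)$ near $1$, the sum 1.3(a) has $|W^\sigma|/|W_H^\sigma|$ terms, each with $\Delta=1$. Therefore $\omega(\operatorname{Lift}_s\Sigma)=\omega(\Sigma)=1$, and the multiple is $1$. Theorem 1.4 is proved.

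## Appendix

**A.1.** We justify 3.1(c). Write the pair as $(\beta\sigma,\gamma_0)$, so that $a'=\gamma_0^k\beta\sigma$. The number $\kappa(\gamma_0)$ is the value at $\gamma_\kappa$ of the character of $H(F)$ defined by the central element $s\in\hat H$. After twisting $\Sigma$ by a power of this character, we may assume that $k=0$.

The group $H$ belongs to a twisted endoscopic datum for base change from $F$ to $F_n$, see [Ko3]. The space $\tilde G_a$ is an inner form of $\tilde G_{\sigma^n}$, and the norm of $a'$ is $\gamma_0$. By [MW4, XI], the twisted transfer of a stable virtual character is a virtual character. So it is enough to show:

(a) *The twisted transfer factor on $\tilde G_a$ is a constant multiple of $\kappa(\beta)\Delta(\gamma_\kappa,\gamma_0)$.*

**A.2.** For $a=\sigma^n$ this is the main result of [Ko3]. Its proof has two parts. First, the terms other than $\Delta_{III}$ agree with the ordinary ones; these terms do not involve the inner twist. Second, $\Delta_{III}$ is a pairing in the hypercohomology of the complex $1-\sigma:RS\to RS$, where $R$ is restriction of scalars from $F_n$. The computation in [Ko3, A.2] takes place in the torus $S$. For a class $(\beta,\gamma_0)$ whose $a$ has trivial Newton point, it evaluates the pairing as $\kappa(\beta)$ times the Langlands pairing which gives the ordinary $\Delta_{III}$.

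For general basic $a$ we compare two elements of $\tilde G_a$, following the argument for ordinary transfer factors in [K, 2.2]. Denote the data of the second element by bars. Let $S'$ be the quotient of $S\times\bar S$ by the antidiagonal centre of $G$. Let $U'$ be the analogous quotient for the simply connected cover of the derived group.

By [KS, 4.4], the relative term $\Delta_{III}$ is a pairing for the complex $RU'\to RS'$, which maps to $RS'\to RS'$. The dual class is pulled back from the second complex, because $(\kappa,\bar\kappa)$ is a Galois-fixed element of the dual of $S'$. The relative invariant maps to the class of $\bigl((\beta^{-1},\bar\beta),(\gamma_0^{-1},\bar\gamma_0)\bigr)$.

For this class the Newton point is trivial, since the two central Newton points cancel in $S'$. So the computation above applies to the torus $S'$. It shows that the ratio of the two twisted transfer factors is the ratio of the two expressions in (a). This proves (a).
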